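\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ru}{\operatorname{R}_u}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

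\title{Margulis' Arithmeticity Theorem without an ambient group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the $S$-arithmetic groups whose non-compact factors have rank at least two among all finitely generated Zariski dense subgroups of simple groups in characteristic zero. They are exactly the groups having a boundary which satisfies the gallery axioms of a higher rank spherical building almost everywhere. No ambient locally compact group, discreteness or invariant measure is assumed. The proof constructs locally compact root groups out of the measure class of the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Margulis proved that higher rank lattices are super-rigid, and deduced that they are arithmetic \cite{margulis}. Bader and Furman \cite{BF-nonlattices} removed the lattice assumption from the first of these theorems, replacing it by the ergodicity of a chain of commuting subgroups of an ambient group. Outside the class of lattices, however, super-rigidity does not imply arithmeticity: this was Platonov's conjecture, which Bass and Lubotzky disproved \cite{BL}. The purpose of this note is to prove an arithmeticity theorem in which neither a lattice nor an ambient group is given. The hypothesis concerns only the boundary of the group.

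Following \cite[Definition~2.3]{BF-icm}, a \emph{boundary} of a countable group $\Gamma$ is an amenable Lebesgue $\Gamma$-space $B$ for which the projection $B\times B\to B$ is relatively isometrically ergodic. We recall the meaning of the last condition in \S\ref{sec:boundary}. Every countable group has a boundary, for instance the Poisson boundary of any symmetric generating measure \cite[Theorem~2.7]{BF-icm}.

Let $(W,I)$ be a finite Coxeter system with Coxeter matrix $(m_{st})$ and longest element $w_0$. Let $B$ be a Lebesgue space with a factor map $\pi_s:B\to V_s$ for each $s\in I$. We call the points of $B$ \emph{chambers} and the fibers of $\pi_s$ \emph{$s$-panels}. A \emph{random gallery of type} $\mathbf{s}=(s_1,\ldots,s_n)$ is a sequence $(b_0,\ldots,b_n)$, where $b_0$ is a random chamber and, given the preceding chambers, $b_j$ is drawn from the conditional measure on the $s_j$-panel of $b_{j-1}$. This defines a Lebesgue space $B(\mathbf{s})$, with an endpoint map $(b_0,\ldots,b_n)\mapsto (b_0,b_n)$.

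\begin{defn} \label{def:building}
We call $B$ a \emph{measurable building} of type $W$ if the following hold.
\begin{itemize}
\item[(B1)] For $s\neq t$, the endpoint maps of $B(s,t,s,\ldots)$ and $B(t,s,t,\ldots)$, both words having $m_{st}$ letters, are essentially injective and push forward to the same measure class.
\item[(B2)] For some reduced word $\mathbf{s}$ of $w_0$, the endpoint map is an isomorphism from $B(\mathbf{s})$ onto $B\times B$ with the product measure class.
\end{itemize}
A \emph{higher rank boundary} of $\Gamma$ is a boundary which is a measurable building, with $\Gamma$-equivariant maps $\pi_s$, whose Coxeter diagram has no isolated vertex.
\end{defn}

Some condition on the diagram is needed, since every Lebesgue space is a measurable building of type $A_1$ with a single panel.

Let $\bG$ be a connected adjoint simple complex algebraic group. We call $\Lambda<\bG(\mathbb{C})$ \emph{higher rank arithmetic} if there are a number field $F\subset\mathbb{C}$, an $F$-structure on $\bG$ and a finite non-empty set $S$ of places of $F$ with the following properties: $\bG$ has $F_{\mathfrak p}$-rank at least two for every $\mathfrak p\in S$, the group $\bG(F_{\mathfrak p})$ is compact for every archimedean $\mathfrak p\notin S$, and $\Lambda$ is commensurable with $\bG(\mathcal{O}_S)$.

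\begin{theorem} \label{thm:main}
Let $\Gamma$ be a finitely generated group with a higher rank boundary. Then, for every connected adjoint simple complex algebraic group $\bG$, every Zariski dense homomorphic image of $\Gamma$ in $\bG(\mathbb{C})$ is higher rank arithmetic.

In particular, a finitely generated Zariski dense subgroup of $\bG(\mathbb{C})$ is higher rank arithmetic if and only if it has a higher rank boundary.
\end{theorem}

Bader and Furman proposed the \emph{generalized Weyl group} $W_{\Gamma,B}=\Aut_\Gamma(B\times B)$ as an indicator of higher rank for an arbitrary group \cite{BF-weyl}. If $\Gamma$ is Zariski dense in a non-compact simple real Lie group $G$, then the boundary map induces a homomorphism from $W_{\Gamma,B}$ to the Weyl group $W_G$, taking the flip to $w_0$ \cite[Theorem~3.4]{BF-icm}. Our second theorem says that, among discrete groups, only lattices can realize all of $W_G$. It needs no finite generation.

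\begin{theorem} \label{thm:weyl}
Let $G$ be the group of real points of a connected adjoint $\mathbb{R}$-simple algebraic group of real rank at least two, and let $\Gamma<G$ be discrete and Zariski dense. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is a lattice in $G$.
\item $\Gamma$ has a higher rank boundary.
\item For some boundary $B$ of $\Gamma$, the homomorphism $W_{\Gamma,B}\to W_G$ is onto.
\end{enumerate}
\end{theorem}

Both theorems are proved in \S\ref{sec:main}. When $G$ has type $A_2$, for example $G=\PGL_3(\mathbb{R})$, the subgroup $\{1,w_0\}$ is maximal in $W_G$. Theorem~\ref{thm:weyl} is then a rank rigidity dichotomy: either $\Gamma$ is a lattice, or all of its generalized Weyl groups have image of order two in $W_G$.

\begin{example} \label{ex:classical}
Let $G$ be a finite product of simple groups of rank at least two over local fields, and let $B$ be its space of minimal parabolic subgroups, with the Lebesgue class and the usual panels. By the Bruhat decomposition, the non-stammering galleries of a reduced type issuing from a given chamber are analytic coordinates on the corresponding Bruhat cell. This gives (B1) and (B2). Moreover, $B$ is a boundary of every lattice in $G$, see \cite[Remarks~2.4 and Theorem~2.5]{BF-icm}; the proof there uses only Mautner's lemma and applies over any local field. Thus higher rank arithmetic groups have higher rank boundaries. So do their extensions with amenable kernel, such as $\SL_3(\mathbb{Z})\ltimes\mathbb{Z}^3$.
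\end{example}

The main step is Theorem~\ref{thm:lebesgue}: in every Zariski dense representation, a higher rank boundary is mapped to an absolutely continuous measure on a flag variety. To prove it we show that a generic root elation preserves the conditional measure class on a panel. The Mackey--Weil theorem then makes the group of such elations locally compact.

The closest earlier work is that of Bader, Caprace and L\'ecureux \cite{BCL}, who study linear representations of lattices in $\widetilde{A}_2$-buildings by means of projectivities at infinity; see \cite{Derimay,LW} for further work on such lattices. There the local compactness is supplied by the affine building. We borrow from that circle of ideas the use of perspectivities, and from the theory of generalized polygons the fact that an elation acts on a panel as a projectivity. Theorem~\ref{thm:main} may be viewed as a measurable counterpart of the theorem of Burns and Spatzier on topological buildings \cite{BS}. Our use of non-commuting root groups is akin to the high entropy method of Einsiedler and Katok \cite{EK}, by which Fr\k{a}czyk and Lee characterized lattices through the finiteness of a Bowen--Margulis--Sullivan measure \cite{FL}. That method needs an invariant measure, whereas we only have a measure class. The passage from absolute continuity to finite covolume adapts an observation of Margulis on doubly ergodic discrete groups, see \cite[\S1]{DH} and \cite{LTV}.

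We do not treat positive characteristic, arithmetic groups with rank one factors, or general subgroups lying strictly between $\{1,w_0\}$ and $W_G$.

\section{Measurable buildings} \label{sec:buildings}

In this section $B$ is a measurable building. We choose a probability measure $\nu$ in its class and write $\nu_v$ for the conditional measure on a panel $v$. All statements about distributions and independence are meant up to equivalence of measures, so they do not depend on this choice.

Segments and reversals of random galleries are random galleries. By (B1), a braid move on a word $\mathbf{s}$ induces an isomorphism of gallery spaces which preserves the endpoints. Hence (B2) holds for every reduced word of $w_0$. Recall also that every reduced word is an initial segment of a reduced word of $w_0$.

Fix $s\neq t$ in $I$ and put $m=m_{st}$. A \emph{random root} is a random gallery $e=(e_1,\ldots,e_m)$ whose type alternates between $s$ and $t$. It has panels $v_0,\ldots,v_m$, of alternating types $s$ and $t$, such that $e_j$ lies in $v_{j-1}$ and in $v_j$. We call $v_0$ and $v_m$ its \emph{ends}. There are two kinds of roots, according to the type of $v_0$, and the following lemma applies to each.

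\begin{lemma} \label{lem:apartment}
\begin{enumerate}
\item Given the ends of a random root $e$, the chamber $e_1$ is distributed according to $\nu_{v_0}$, and $e_m$ according to $\nu_{v_m}$.
\item Let $e,e'$ be random roots with the same ends, independent given these ends. Then any $m+1$ cyclically consecutive terms of $(e_1,\ldots,e_m,e'_m,\ldots,e'_1)$ form a random gallery.
\end{enumerate}
\end{lemma}

\begin{proof}
By (B1) we may glue the two alternating galleries of length $m$ along their endpoints. This gives a Lebesgue space $A$ of closed galleries $(a_j)_{j\in\mathbb{Z}/2m}$, in which $(a_0,a_1,\ldots,a_m)$ and $(a_0,a_{-1},\ldots,a_{-m})$ are random galleries and everything is determined by $(a_0,a_m)$. Let $v$ be the panel of the step $a_0,a_1$ and $v'$ the panel of the step $a_m,a_{m+1}$. Then
\[ e=(a_1,\ldots,a_m) \quad\mbox{and}\quad e'=(a_0,a_{-1},\ldots,a_{1-m}) \]
are random roots from $v$ to $v'$.

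Given $e'$, the chamber $a_m$ is distributed according to $\nu_{v'}$. As $e'$ is a function of $(a_0,a_m)$, Fubini's theorem shows that it is a function of $(a_0,v')$. Hence $a_m$ is distributed according to $\nu_{v'}$ given $(a_0,v')$. Symmetrically, $e$ is a function of $(v,a_m)$, and given this pair $a_0$ is distributed according to $\nu_v$. Therefore, given $(v,v')$, the pair $(a_0,a_m)$ is distributed according to $\nu_v\times\nu_{v'}$. Since $a_0$ is the first chamber of $e'$ and $a_m$ is the last chamber of $e$, this proves (1). It also shows that $e$ and $e'$ are independent given their ends, so $A$ is the space considered in (2).

In particular the exchange of $e$ and $e'$, which is the relabeling $j\mapsto 1-j$, preserves the class of $A$. Interchanging $s$ and $t$ in the argument, so does $j\mapsto -1-j$. Under the group generated by these two relabelings, every string of $m+1$ consecutive indices is equivalent to $(0,\ldots,m)$ or to $(0,\ldots,-m)$. This proves (2).
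\end{proof}

\section{Algebraic representations of boundaries} \label{sec:boundary}

For this section and the next we fix a countable group $\Gamma$ with a boundary $B$, a field $k=\mathbb{Q}_p$ with $p\leq\infty$ (where $\mathbb{Q}_\infty=\mathbb{R}$), a connected adjoint semisimple $k$-group $\bG$, and a homomorphism $\rho:\Gamma\to G$ with Zariski dense image. Here $G=\bG(k)$, and we use the same convention for other $k$-groups denoted by bold letters.

Relative isometric ergodicity means the following. Suppose $\Gamma$ acts on a Borel bundle $M\to V$ of separable metric spaces, isometrically on the fibers. If a $\Gamma$-map $B\times B\to M$ covers a $\Gamma$-map $B\to V$ of the first coordinate, then it depends only on the first coordinate. This implies that $B$ and $B\times B$ are isometrically ergodic, and in particular ergodic \cite[Remarks~2.4]{BF-icm}.

The next proposition is contained in \cite[Theorem~3.4]{BF-icm} and its proof when $k=\mathbb{R}$, and a version for other fields is announced there. We include a proof of the form we need.

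\begin{prop} \label{prop:gate}
There are a parabolic $k$-subgroup $\bQ<\bG$, with a Levi $k$-subgroup $\bL$, and a $\Gamma$-map $\phi:B\to\cF=G/Q$ for which the following hold. We denote by $Q(b)$ the conjugate of $\bQ$ corresponding to $\phi(b)$.
\begin{enumerate}
\item Every $\Gamma$-map from $B$ to the $k$-points of a $k$-$\bG$-variety takes a.e.\ $b$ to a point fixed by $Q(b)$.
\item For a.e.\ $(b,b')$ the groups $Q(b)$ and $Q(b')$ are opposite. Every $\Gamma$-map from $B\times B$ to the $k$-points of a $k$-$\bG$-variety takes a.e.\ $(b,b')$ to a point fixed by $Q(b)\cap Q(b')$.
\item There is an open subgroup $C<L$, compact modulo the $k$-points of the central torus of $\bL$, such that $\phi\times\phi:B\times B\to G/L\subset\cF\times\cF$ lifts to a $\Gamma$-map into $G/C$.
\item $\bQ$ contains no $k$-simple factor of $\bG$ in which the image of $\Gamma$ is unbounded.
\end{enumerate}
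\end{prop}

We use two known facts. The first is that the $\Gamma$-maps from an ergodic $\Gamma$-space to $k$-points of $k$-$\bG$-varieties have an initial object, which is a map into $G/H\subset(\bG/\bH)(k)$ for a $k$-subgroup $\bH$ \cite[Proposition~4.2 and Theorem~4.3]{BF-products}. The second concerns a $k$-group $\bH$ acting on a $k$-variety $\mathbf{Y}$. The $H$-orbits in $\Prob(Y)$ are locally closed. Moreover, the stabilizer of a measure normalizes a $k$-subgroup $\bH_0$ which fixes the support pointwise, and has precompact image in $(N_{\bH}(\bH_0)/\bH_0)(k)$. See \cite[\S1]{BDL}, and also \cite[\S3.2]{zimmer}.

\begin{proof}
Let $\phi:B\to G/H$ and $\psi:B\times B\to G/L$ be the initial objects. We may arrange that $\bL<\bH$ and that $\psi(b,b')$ lies over $\phi(b)$. Let $\bR$ and $\bU$ be the solvable and the unipotent radical of $\bH$. By minimality, $H$ is Zariski dense in $\bH$.

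Let $Y$ be the compact space of minimal parabolic $k$-subgroups of $\bH^0$. By amenability, $\phi$ lifts to a $\Gamma$-map into $G\times_H\Prob(Y)$. By ergodicity this map takes values in a single orbit $G/J$, where $J<H$ is the stabilizer of a measure on $Y$. By minimality, $J$ is Zariski dense in $\bH$, so the associated group $\bH_0$ is normal in $\bH$. As $\bH_0$ fixes a point of $Y$, its image in $\bH/\bR$ contains no isotropic simple factor, and so has a compact group of $k$-points. We conclude that
\begin{equation} \label{eq:precompact}
J \mbox{ has precompact image in } (\bH/\bR)(k).
\end{equation}

We claim that $\bL\bU=\bH$. Let $\bN$ be $\bR$ or $\bU$, and suppose that $(\bH/\bL\bN)(k)$ has a compatible $J$-invariant metric. Applying relative isometric ergodicity to the bundle $G\times_J(\bH/\bL\bN)(k)\to G/J$, we see that the image of $\psi(b,b')$ in $\bG/\bL\bN$ depends only on $b$. Then $\bL\bN=\bH$, by the minimality of $\bH$. For $\bN=\bR$ the metric exists by \eqref{eq:precompact}, so $\bL\bR=\bH$. It follows that $\bH/\bL\bU$ is a quotient of the torus $\bR/\bU$, on which $\bH$ acts by translations composed with a finite group of automorphisms. So the metric exists for $\bN=\bU$ as well, and the claim follows.

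By the Borel--Tits theorem \cite{BT}, there is a parabolic $k$-subgroup $\bQ\supset\bH$ with $\bU\subset\Ru(\bQ)$. Then $\bH\cap\Ru(\bQ)=\bU$. The essential image of $\phi$ is $\Gamma$-invariant, hence Zariski dense, so the morphism $\bG/\bL\to\bG/\bH\times\bG/\bH$ induced by $\phi\times\phi$ is dominant. Therefore
\begin{align*}
\dim\bG &\leq 2\dim\bH-\dim\bL \leq 2\dim\bU+\dim\bH/\bU \\
&\leq 2\dim\Ru(\bQ)+\dim\bQ/\Ru(\bQ)=\dim\bG .
\end{align*}
Equality holds throughout. Thus $\bH=\bQ$, the group $\bL$ is a Levi subgroup of $\bQ$, and the connected group $Q(b)\cap Q(b')$ is the stabilizer of $\psi(b,b')$. This proves (1) and (2).

By \eqref{eq:precompact}, $J$ lies in an open subgroup $J'<Q$ which contains $R$ cocompactly. Indeed, for $p<\infty$ a compact subgroup of $(\bQ/\bR)(k)$ lies in a compact open one, and for $p=\infty$ this group is itself compact, because $J$ is Zariski dense. Put $C=J'\cap L$. As $Q=J'L$, the fiber product of $G/J'$ and $G/L$ over $G/Q$ is $G/C$. This proves (3).

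Finally, suppose that $\bQ$ contains a simple factor $\bG_1$. The projection $\bQ\to\bG_1$ kills $\bR$, so \eqref{eq:precompact} gives a $\Gamma$-map $B\to G_1/K$ with $K$ compact. This map is constant by isometric ergodicity, so the image of $\Gamma$ in $G_1$ is bounded. This proves (4).
\end{proof}

\section{Algebraic representations of galleries} \label{sec:galleries}

We keep the setting of \S\ref{sec:boundary}, and assume from now on that $B$ is a higher rank boundary. We show that $\phi$ takes panels to residues and respects projections.

Let $P$ be a parabolic $k$-subgroup containing a conjugate of $\bQ$. Its \emph{residue} is the variety of the conjugates of $\bQ$ contained in $P$. This is a closed $P$-orbit in $\bG/\bQ$, on which $\Ru(P)$ acts trivially. Two of its points are \emph{opposite in $P$} if their images in $P/\Ru(P)$ are opposite parabolic subgroups. In that case their unipotent radicals intersect in $\Ru(P)$. For any parabolic subgroup $Q'$ we put
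\[ \proj_P(Q')=(Q'\cap P)\Ru(P). \]
Note that $g\cdot\proj_P(Q')=\proj_{g\cdot P}(g\cdot Q')$, where $g\in G$ acts by conjugation. For a panel $v$ of $B$ we write $\mu_v=\phi_*\nu_v$.

\begin{lemma} \label{lem:residue}
Let $s\in I$. For a.e.\ $s$-panel $v$ there is a parabolic $k$-subgroup $P(v)$ such that $\mu_v$ is carried by the residue of $P(v)$ and vanishes on its proper closed subvarieties. The group $P(\pi_s(b))$ is the image of $Q(b)$ under a $G$-map depending only on $s$.
\end{lemma}

\begin{proof}
Let $d$ be the least dimension of a closed subvariety of positive $\mu_v$-measure. By ergodicity it does not depend on $v$. The irreducible closed subvarieties of dimension $d$ and positive measure intersect pairwise in null sets, so there are countably many of them. Each has a Zariski dense set of $k$-points. Consider the set of $b$ such that $\phi(b)$ lies on exactly one of the subvarieties associated in this way with $\pi_s(b)$. It is $\Gamma$-invariant and not null, hence conull. Denote this subvariety by $Z(b)$. These constructions are measurable, since all subvarieties occur in countably many algebraic families.

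The space $B(s)$ is a factor of $B\times B$, so it is ergodic. The event $Z(b_0)=Z(b_1)$ is invariant and has positive measure in $B(s)$, so it is conull. Thus $Z(b)$ depends only on the panel $v=\pi_s(b)$, and it carries $\mu_v$.

Embed $\bG/\bQ$ equivariantly in a projective space. By ergodicity there is a degree such that a.e.\ $Z(b)$ is cut out by the space of forms of that degree which vanish on it. This space of forms defines a $\Gamma$-map from $B$ to a Grassmannian. By Proposition~\ref{prop:gate}(1), $Q(b)$ preserves $Z(b)$. So the stabilizer $P(v)$ of this subvariety contains $Q(b)$ for $\nu_v$-a.e.\ $b$. It is therefore parabolic, and its residue carries $\mu_v$. The residue then contains $Z(b)$, and equals it because it is a single $P(v)$-orbit.

The last assertion holds because the conjugacy class of $P(v)$ is constant, by ergodicity.
\end{proof}

\begin{lemma} \label{lem:projection}
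Let $(b_0,\ldots,b_n)$ be a random gallery of reduced type, and let $v$ be the panel of its last step. Write $Q_j=Q(b_j)$ and $P=P(v)$. Almost surely the following hold.
\begin{enumerate}
\item $Q_{n-1}=\proj_P(Q_j)$ for every $j<n$.
\item $Q_n$ is opposite to $Q_{n-1}$ in $P$.
\item The $k$-points of $\bigcap_{j<n}\Ru(Q_j)$ act transitively on the $k$-points of the residue of $P$ which are opposite to $Q_{n-1}$ in $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the gallery to a random gallery $(b_0,\ldots,b_N)$ whose type is a reduced word of $w_0$. By (B2), each $Q_j$ is an equivariant function of $(b_0,b_N)$. By Proposition~\ref{prop:gate}(2), each $Q_j$ contains $L'=Q_0\cap Q_N$. Comparing dimensions, $L'$ is a Levi subgroup of each of them. Let $M$ be the Levi subgroup of $P$ containing $L'$. Then each $Q_j\cap M$ is a parabolic subgroup of $M$ with Levi subgroup $L'$, and $\proj_P(Q_j)=(Q_j\cap M)\Ru(P)$.

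Fix $j<n$. The group $Q_j\cap P$ acts on the residue through $Q_j\cap M$, so it has a dense open orbit. This orbit depends only on $b_0,\ldots,b_{n-1}$. By Lemma~\ref{lem:residue} it almost surely contains $Q_n$. The orbit of $Q_n$ has dimension $\dim(Q_j\cap M)-\dim(Q_j\cap Q_n\cap M)$, while the residue has dimension
\[ \tfrac12(\dim M-\dim L')=\dim(Q_j\cap M)-\dim L'. \]
Hence $Q_j\cap Q_n\cap M=L'$. That is, $Q_j\cap M$ is the unique parabolic subgroup of $M$ which contains $L'$ and is opposite to $Q_n\cap M$. In particular it is the same group for all $j<n$, which proves (1) and (2). Its unipotent radical is a $k$-group lying in every $\Ru(Q_j)$, $j<n$, and it acts simply transitively on the parabolic subgroups of $M$ opposite to $Q_{n-1}\cap M$. This proves (3).
\end{proof}

\begin{lemma} \label{lem:rank}
Every $k$-simple factor of $\bG$ in which the image of $\Gamma$ is unbounded has $k$-rank at least two.
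\end{lemma}

\begin{proof}
Replacing $\bG$ by this factor, suppose it has rank one. By Proposition~\ref{prop:gate}(4), $\bQ$ is a proper parabolic subgroup, hence a maximal one. As $\phi$ is not constant, (B2) shows that for some $s$ the residues of the $s$-panels are not points. So $P(v)=\bG$ for a.e.\ $s$-panel $v$. Choose $t$ with $m_{st}\geq 3$. The word $(s,t,s)$ is reduced, and for a random gallery of this type Lemma~\ref{lem:projection}(1) gives $Q_0=Q_2=Q_1$. But $Q_0$ and $Q_1$ are opposite by Lemma~\ref{lem:projection}(2), a contradiction.
\end{proof}

\section{Locally compact root groups} \label{sec:rootgroups}

In this section we consider at once a finite or countable family of homomorphisms $\rho_i:\Gamma\to\bG_i(k_i)$, each as in \S\ref{sec:boundary}. We put $\phi=(\phi_i):B\to\prod_i\cF_i$ and let $\mu_v=\phi_*\nu_v$ be the joint distribution. The symbols $Q(b)$, $P(v)$, $\Ru$ and $\proj$ are now understood coordinatewise.

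For a chamber $b$ in a panel $v$, let $\Omega(b,v)\subset\prod_i\cF_i$ be the set of points opposite to $Q(b)$ in $P(v)$. By Lemma~\ref{lem:projection}(2) it almost surely carries $\mu_v$. The Polish group
\[ E(b,v)=\prod_i E_i(b,v), \qquad E_i(b,v)=\bigl(\Ru(Q_i(b))/\Ru(P_i(v))\bigr)(k_i), \]
acts simply transitively on $\Omega(b,v)$.

\begin{theorem} \label{thm:rootgroup}
Let $s\in I$. For a.e.\ $b$, with $v=\pi_s(b)$, there are a locally compact second countable group $D$ and a continuous injective homomorphism $D\to E(b,v)$ such that the class of $\mu_v$ is the image of the Haar class of $D$ under an orbit map.
\end{theorem}

The theorem rests on the following lemma, which is the heart of this note.

\begin{lemma} \label{lem:elation}
For a.e.\ $b$, with $v=\pi_s(b)$, and for $\mu_v\times\mu_v$-a.e.\ $(x,y)$, the element of $E(b,v)$ which takes $x$ to $y$ preserves the class of $\mu_v$.
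\end{lemma}

\begin{proof}
Choose $t$ with $m=m_{st}\geq 3$. For a random root $e$, Lemma~\ref{lem:projection}(1), applied to $e$ extended by one step, gives $Q(e_m)=\proj_{P(v_m)}Q(e_1)$. Combining this with Lemma~\ref{lem:apartment}(1), we get that for the two ends $z,z'$ of a random root of either kind, taken in either order, almost surely
\begin{equation} \label{eq:perspectivity}
\mu_{z'}\sim(\proj_{P(z')})_*\,\mu_z .
\end{equation}

Take three random roots $e,e',e''$ with common ends $v_0,v_m$, independent given the ends, with $v_m$ of type $s$. Denote their panels by $v_j$, $v'_j$ and $v''_j$. Draw one more chamber $f$ from the panel $v_{m-1}$, independently of the rest, and let $w$ be the other panel of $f$ whose type is $s$ or $t$. By Lemma~\ref{lem:apartment}(2) and the choice of $f$, each of the following is a random root:
\[
\begin{array}{ll}
(e_{m-1},e_m,e'_m,\ldots,e'_3) & \mbox{with ends } v_{m-2} \mbox{ and } v'_2,\\
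(f,e_m,e'_m,\ldots,e'_3) & \mbox{with ends } w \mbox{ and } v'_2,\\
(e_1,\ldots,e_{m-1},f) & \mbox{with ends } v_0 \mbox{ and } w.
\end{array}
\]
The same holds with $e''$ in place of $e'$. So \eqref{eq:perspectivity} almost surely holds for all these pairs of ends, as well as for $v_0,v_m$.

By Lemma~\ref{lem:projection}(2) and (3), applied to $(e_1,\ldots,e_m,e'_m)$ and $(e_1,\ldots,e_m,e''_m)$, there is $u\in\prod_i\bG_i(k_i)$ with
\[ u\in\bigcap_{j=1}^m\Ru(Q(e_j)) \quad\mbox{and}\quad u\cdot Q(e'_m)=Q(e''_m). \]
We record three properties of $u$.

(a) For $0<j<m$ we have $u\in\Ru(P(v_j))$, because $Q(e_j)$ and $Q(e_{j+1})$ are opposite in $P(v_j)$. Since $m\geq 3$, this applies to $j=m-2$. So $u$ acts trivially on the residue of $P(v_{m-2})$, and $u_*\mu_{v_{m-2}}=\mu_{v_{m-2}}$.

(b) The element $u$ fixes $P(v_0)$, $P(v_m)$ and $P(w)$. Indeed it lies in $Q(e_1)$, in $Q(e_m)$, and in $\Ru(P(v_{m-1}))\subset Q(f)$.

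(c) We have $u\cdot P(v'_2)=P(v''_2)$. To see this, suppose that $u\cdot Q(e'_j)=Q(e''_j)$ for some $j\geq 2$. Then $u\cdot P(v'_{j-1})=P(v''_{j-1})$ by Lemma~\ref{lem:residue}. Lemma~\ref{lem:projection}(1), applied to $(e_1,e'_1,\ldots,e'_j)$, gives $Q(e'_{j-1})=\proj_{P(v'_{j-1})}Q(e_1)$, and likewise for $e''$. As $u$ fixes $Q(e_1)$, we get $u\cdot Q(e'_{j-1})=Q(e''_{j-1})$. Descending from $j=m$ proves (c).

We now transport the invariance in (a) along \eqref{eq:perspectivity}, using (b), (c) and the equivariance of projections:
\begin{align*}
u_*\mu_{v'_2} &\sim (\proj_{P(v''_2)})_*\,u_*\mu_{v_{m-2}} = (\proj_{P(v''_2)})_*\,\mu_{v_{m-2}} \sim \mu_{v''_2},\\
u_*\mu_{w} &\sim (\proj_{P(w)})_*\,u_*\mu_{v'_2} \sim (\proj_{P(w)})_*\,\mu_{v''_2} \sim \mu_{w},\\
u_*\mu_{v_0} &\sim (\proj_{P(v_0)})_*\,u_*\mu_{w} \sim (\proj_{P(v_0)})_*\,\mu_{w} \sim \mu_{v_0},\\
u_*\mu_{v_m} &\sim (\proj_{P(v_m)})_*\,u_*\mu_{v_0} \sim (\proj_{P(v_m)})_*\,\mu_{v_0} \sim \mu_{v_m}.
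\end{align*}
On $\Omega(e_m,v_m)$, the element $u$ acts as the element of $E(e_m,v_m)$ which takes $\phi(e'_m)$ to $\phi(e''_m)$. By Lemma~\ref{lem:apartment}(1), given $e$ this pair of points is distributed according to $\mu_{v_m}\times\mu_{v_m}$. The lemma follows, with $b=e_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rootgroup}]
Let $D$ be the group of all elements of $E(b,v)$ which preserve the class of $\mu_v$. It is a Borel subgroup, since equivalence of measures is a Borel relation. By Lemma~\ref{lem:elation} and Fubini's theorem, $\mu_v$ is carried by a single $D$-orbit. Identifying $D$ with this orbit, we obtain a left quasi-invariant probability measure on the standard Borel group $D$. By the Mackey--Weil theorem \cite[Theorem~7.1]{mackey}, such a group has a locally compact second countable group topology with the given Borel structure, and the measure lies in its Haar class. The inclusion of $D$ in $E(b,v)$ is a Borel homomorphism of Polish groups, so it is continuous.
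\end{proof}

\section{Only absolutely continuous boundary measures} \label{sec:lebesgue}

We now specialize to a finite family $\rho_p:\Gamma\to\bG_p(\mathbb{Q}_p)$ indexed by distinct $p\leq\infty$. We write $G=\prod_p\bG_p(\mathbb{Q}_p)$ and $\cF=\prod_p\cF_p$, and similarly we let $L$ and $C$ be the products of the groups given by Proposition~\ref{prop:gate}.

\begin{theorem} \label{thm:lebesgue}
The measure $\mu_v$ of a.e.\ panel is absolutely continuous on its residue, and $\phi_*\nu$ is absolutely continuous on $\cF$.
\end{theorem}

The following standard fact will be needed here and in \S\ref{sec:main}.

\begin{lemma} \label{lem:split}
Suppose that a locally compact group $D$ injects continuously into a finite product $\prod_p H_p$, where $H_p$ is a Lie group over $\mathbb{Q}_p$. Then $D$ has an open subgroup $\prod_p D_p$, where $D_\infty$ is a connected Lie subgroup of $H_\infty$, and $D_p$ is a compact subgroup of $H_p$ for $p<\infty$.
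\end{lemma}

\begin{proof}
By the Gleason--Yamabe theorem, $D$ has an open subgroup $D'$ with an arbitrarily small compact normal subgroup $K$ such that $D'/K$ is a connected Lie group. Then $D'=D^0K$. If $K$ is small, its image in $H_\infty$ is trivial and its image in $H_p$ is pro-$p$ for $p<\infty$. So $K$ is the product of these images. The image of $D^0$ in $H_p$ is trivial for $p<\infty$. Hence $D'=D^0\times K$, and we take $D_\infty=D^0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lebesgue}]
Apply Lemma~\ref{lem:split} to the group $D$ of Theorem~\ref{thm:rootgroup}. The groups $E_p(b,v)$ are unipotent, so $D_p$ is open in the algebraic subgroup $\exp(\operatorname{Lie}D_p)$. An orbit of $\prod_pD_p$ has positive $\mu_v$-measure. By Lemma~\ref{lem:residue} none of these algebraic subgroups can be proper. Thus $D$ is open in $E(b,v)$, and $\mu_v$ is absolutely continuous.

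Let $(b_0,\ldots,b_N)$ be a random gallery whose type is a reduced word of $w_0$, and condition on $b_0$. For each $p$, let $\mathbf{Z}_p$ be the variety of sequences $(x_0,\ldots,x_N)$ in $\bG_p/\bQ_p$ which start at $\phi_p(b_0)$, and in which consecutive terms lie in a common residue of the prescribed type. It is an iterated bundle of residues, so it is smooth and irreducible. By the first paragraph, the distribution of $(\phi(b_0),\ldots,\phi(b_N))$ is absolutely continuous on $\prod_p\mathbf{Z}_p(\mathbb{Q}_p)$.

By (B2), $\phi(b_N)$ is distributed according to $\phi_*\nu$, whose marginals have Zariski dense supports. So each endpoint morphism $\mathbf{Z}_p\to\bG_p/\bQ_p$ is dominant. In characteristic zero it is then a submersion outside a proper subvariety. Hence $\phi_*\nu$ is absolutely continuous.
\end{proof}

For a simple factor $G_1$ of $G$, let $G_1^+$ be the subgroup generated by its unipotent elements. When $G_1$ is non-compact, this is an open simple subgroup of finite index \cite[Chapter~I]{margulis}.

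\begin{prop} \label{prop:invariant}
Assume that $G$ is non-trivial, and that the image $\Lambda$ of $\Gamma$ is discrete in $G$ and unbounded in every simple factor. Then for some simple factor $G_1$ there is a non-zero $G_1^+$-invariant vector in $L^2(\Lambda\backslash G)$.
\end{prop}

\begin{proof}
Let $\eta$ be the image of $\nu\times\nu$ in $G/C$, given by Proposition~\ref{prop:gate}(3). The space $G/C$ is a covering, with countable fibers, of the open set $G/L\subset\cF\times\cF$. By Theorem~\ref{thm:lebesgue}, $\eta$ is absolutely continuous with respect to the invariant measure $dx$ on $G/C$. In particular it has no atoms, as $\cF$ has positive dimension. Since $\eta$ is also ergodic, it is conservative. Thus, if $A\subset G/C$ is compact and $\eta(A)>0$, then $\eta$-a.e.\ point of $A$ is returned to $A$ by infinitely many elements of $\Lambda$. The set of such points has positive $dx$-measure.

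Choose $f\in C_c(G)$, non-negative and right invariant under a good maximal compact subgroup, such that $\bar f(gC)=\int_Cf(gc)\,dc$ is at least $1$ on $A$. Put $\Phi(g)=\sum_{\lambda\in\Lambda}f(\lambda g)$, and let $\pi$ denote the representation of $G$ on $L^2(\Lambda\backslash G)$. Unfolding gives
\begin{equation} \label{eq:diverge}
\int_C\langle\pi(c)\Phi,\Phi\rangle\,dc=\sum_{\lambda\in\Lambda}\int_{G/C}\bar f(\lambda x)\bar f(x)\,dx=\infty .
\end{equation}

Suppose that the conclusion fails. By Lemma~\ref{lem:rank} every simple factor $G_i$ has rank at least two. For such a group, in any unitary representation without $G_i^+$-invariant vectors, the matrix coefficients of unit vectors fixed by a good maximal compact subgroup are $O(\|\Ad g\|^{-\epsilon})$, uniformly, for some $\epsilon>0$ \cite[Theorem~1.1]{oh}. Applying this in the factor where $g=(g_i)$ is largest, we get
\[ \langle\pi(g)\Phi,\Phi\rangle=O(e^{-\epsilon|g|}), \qquad |g|=\max_i\log\|\Ad g_i\|. \]
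As $C$ is compact modulo a central torus, the measure of $\{c\in C\mid |c|\leq r\}$ grows polynomially in $r$. So the left hand side of \eqref{eq:diverge} is finite, a contradiction.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:weyl}} \label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In view of Example~\ref{ex:classical}, only the first assertion needs a proof. Let $\Lambda<\bG(\mathbb{C})$ be a Zariski dense image of $\Gamma$, and let $F$ be the field generated by the traces $\tr\Ad\lambda$, $\lambda\in\Lambda$. It is a finitely generated field. By Vinberg's theorem \cite{vinberg}, $\bG$ has an $F$-structure for which $\Lambda<\bG(F)$.

For distinct embeddings $\sigma_1,\ldots,\sigma_n$ of $F$ in $\mathbb{C}$, the group $\Lambda$ is Zariski dense in $\prod_j\bG^{\sigma_j}$. Otherwise, by Goursat's lemma, two of its projections would differ by an isomorphism of algebraic groups, and the two embeddings would agree on all traces.

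\medskip
\emph{Step 1: $F$ is a number field.}
Suppose that some trace $\tau$ is transcendental. Choose embeddings $\sigma_1,\sigma_2,\ldots$ of $F$ in $\mathbb{C}$ for which the numbers $\sigma_j(\tau)$ are distinct, lie in the upper half plane and have absolute value greater than $\dim\bG$. These embeddings and their complex conjugates are all distinct. Hence for every $n$ the homomorphism
\[ \rho_n:\Gamma\to\prod_{j\leq n}\bG^{\sigma_j}(\mathbb{C}) \]
has Zariski dense image, the target being viewed as a real algebraic group. The image is unbounded in every factor, so $\dim\cF_n\geq n$ by Proposition~\ref{prop:gate}(4). We saw in the proof of Theorem~\ref{thm:lebesgue} that $\cF_n$ is dominated by an iterated bundle of $N$ residues, where $N$ is the length of $w_0$. So there is $s\in I$ for which the dimensions of the groups $E_n(b,\pi_s(b))$ are unbounded in $n$.

Apply Theorem~\ref{thm:rootgroup} to the whole family $(\rho_n)$, at a typical $b$ with $v=\pi_s(b)$. The resulting group $D$ injects continuously into a product of real unipotent groups, so it has no non-trivial compact subgroup. By the Gleason--Yamabe theorem it is a Lie group, and it has countably many components. An orbit of its image in $E_n(b,v)$ carries the $n$-th marginal of $\mu_v$. This marginal is absolutely continuous, by Theorem~\ref{thm:lebesgue} applied to $\rho_n$ alone. So the image of $D$ has positive Haar measure, and $\dim D\geq\dim E_n(b,v)$ for every $n$. This is a contradiction.

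\medskip
\emph{Step 2: $\Lambda$ is a lattice.}
Let $S$ be the set of places $\mathfrak p$ of $F$ such that $\Lambda$ is unbounded in $G_{\mathfrak p}=\bG(F_{\mathfrak p})$. As $\Lambda$ is finitely generated, $S$ is finite and $\Lambda$ lies in a compact subgroup of the adelic points outside $S$. For $T\subset S$ write $G_T=\prod_{\mathfrak p\in T}G_{\mathfrak p}$ and $G_T^+=\prod_{\mathfrak p\in T}G^+_{\mathfrak p}$. Then $\Lambda$ is discrete in $G_S$, and $S\neq\emptyset$ because $\Lambda$ is infinite.

By the remark preceding Step~1, $\Lambda$ is Zariski dense in $\Res_{F/\mathbb{Q}}\bG$. Grouping the places of $S$ by the place of $\mathbb{Q}$ below them and restricting scalars, we are in the setting of \S\ref{sec:lebesgue}. By Lemma~\ref{lem:rank}, $G_{\mathfrak p}$ has rank at least two for every $\mathfrak p\in S$. By Proposition~\ref{prop:invariant}, there are $\mathfrak q\in S$ and a non-zero $G_{\mathfrak q}^+$-invariant $\Phi\in L^2(\Lambda\backslash G_S)$. Since $G_{\mathfrak q}^+$ is normal, $\Phi$ is left invariant, as a function on $G_S$, under the closure $H$ of $\Lambda G_{\mathfrak q}^+$.

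By Lemma~\ref{lem:split}, $H$ is locally a product of a real Lie group and $p$-adic Lie groups. Their Lie algebras are normalized by $\Lambda$, so they are ideals. Hence $H$ coincides near the identity with $G_T$, for some $T\subset S$ containing $\mathfrak q$.

Let $\mathfrak p\in T$. The normalizer of $H\cap G_{\mathfrak p}$ in $G_{\mathfrak p}$ is open, and it is unbounded since it contains $\Lambda$. An unbounded open subgroup of $G_{\mathfrak p}$ contains $G_{\mathfrak p}^+$, by a theorem of Tits \cite{prasad}. By the simplicity of $G_{\mathfrak p}^+$ we get $G_{\mathfrak p}^+<H$. Thus $G_T^+$ is an open subgroup of $H$. As it has finite index in $G_T$, the projection of $\Lambda$ to $G_{S\setminus T}$ is discrete.

If $T\neq S$ this projection is also injective. Then $\Lambda$ has a fundamental domain in $G_S$ of the form $G_T\times A$, and no non-zero $G_T^+$-invariant function is square integrable on such a set. Therefore $T=S$. So $\Phi$ is invariant under a subgroup of finite index in $G_S$, and $\Lambda$ is a lattice in $G_S$.

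\medskip
\emph{Step 3: $\Lambda$ is arithmetic.}
For an archimedean place $\mathfrak p\notin S$, the real algebraic group $G_{\mathfrak p}$ has a bounded Zariski dense subgroup, so it is compact. Hence $\bG(\mathcal{O}_S)$ is discrete in $G_S$. Since $\Lambda$ is bounded outside $S$, the group $\Lambda\cap\bG(\mathcal{O}_S)$ has finite index in $\Lambda$. It is therefore a lattice, and so it has finite index in $\bG(\mathcal{O}_S)$ too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
That (2) implies (1) follows from Proposition~\ref{prop:invariant}, since $G^+$ has finite index in $G$. That (1) implies (3) is seen by taking the boundary of Example~\ref{ex:classical}.

Assume (3). Let $\cF$ be the space of minimal parabolic subgroups of $G$, and let $\mu$ be the image of the measure of $B$ under the boundary map. Then $(\cF,\mu)$ is itself a boundary of $\Gamma$. Indeed, relative isometric ergodicity passes to factors of $B$, and the action of a discrete subgroup on $\cF$ is topologically amenable, hence amenable for every quasi-invariant measure \cite{AR}. We show that $(\cF,\mu)$, with the usual panels, is a measurable building of type $W_G$. As $W_G$ is irreducible of rank at least two, this will prove (2).

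A $\mu\times\mu$-random pair of chambers is opposite, so it spans an apartment of the spherical building of $G$. Label the chambers of this apartment as $c_w$, $w\in W_G$, so that the given pair is $(c_1,c_{w_0})$ and $c_w$ is $s$-adjacent to $c_{ws}$. By (3), the pair $(c_{ww_0},c_w)$ is distributed according to $\mu\times\mu$ for every $w$.

Let $(s_1,\ldots,s_n)$ be a reduced word and put $y_j=s_1\cdots s_j$. The chamber $c_{y_{j-1}}$ is the projection of $c_{y_jw_0}$ to the $s_j$-panel of $c_{y_j}$. For $i<j$, the chamber $c_{y_i}$ lies on a minimal gallery from $c_{y_jw_0}$ to $c_{y_{j-1}}$, at a prescribed Weyl distance. So $c_{y_0},\ldots,c_{y_{j-1}}$ are determined by $c_{y_jw_0}$ and that panel. Given these two data, $c_{y_j}$ is distributed according to the conditional measure of $\mu$ on the panel.

By induction on $j$, the sequence $(c_{y_0},\ldots,c_{y_n})$ is a random gallery of type $(s_1,\ldots,s_n)$ for $\mu$. Being a minimal gallery of a given type, it is determined by its endpoints $(c_1,c_{y_n})$. The distribution of these endpoints depends only on the element $y_n$, and for $y_n=w_0$ it is $\mu\times\mu$. This gives (B1) and (B2), and completes the proof.
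\end{proof}

\end{document}
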